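\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

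\begin{document}

\title{A counterexample to the Gromov--Lawson--Rosenberg conjecture with elementary abelian fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on a closed oriented $n$-manifold of positive scalar curvature, every product of $n$ one-dimensional cohomology classes with coefficients in $\Z/p^l$ vanishes, provided the prime $p$ is large in terms of $n$. For these primes and $n\ge5$, the Gromov--Lawson--Rosenberg conjecture therefore fails for $(\Z/p)^n$. Together with results of Hanke, this determines which manifolds with elementary abelian fundamental group admit positive scalar curvature. The proof enlarges a metric as far as its scalar curvature allows, and bounds the rank of a group acting on the limit.
\end{abstract}

\section{Torsion obstructions to positive scalar curvature}

\begin{definition}
We abbreviate positive scalar curvature to \emph{psc}. A closed oriented $n$-manifold $M$ is \emph{$p$-toral} if $\langle x_1\cup\dots\cup x_n,[M]\rangle\ne0$ for some $l\ge1$ and some $x_1,\dots,x_n\in H^1(M;\Z/p^l)$. Otherwise it is \emph{$p$-atoral}.
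\end{definition}

If a closed spin manifold $M^n$ with fundamental group $\pi$ has a psc metric, its Rosenberg index in $KO_n(C^*_{red}\pi)$ is zero. The Gromov--Lawson--Rosenberg conjecture asserts the converse for $n\ge5$. It holds for the trivial group \cite{Stolz} and for finite groups with periodic cohomology \cite{BGS}. Schick \cite{Schick} disproved it for $\Z^4\times\Z/3$. His obstruction comes from the minimal hypersurfaces of Schoen and Yau \cite{SY}. It needs integral classes of degree one, so it gives no information for finite groups.

The finite analogue of his example is the \emph{toral class}, the image of $[T^n]$ in $H_n(B(\Z/p)^n)$. For odd $p$ it has been open whether a psc manifold can represent this class; see \cite{BR,SchickICM,GH}. Toral manifolds are the case left out by the existence theorems of Hanke \cite{H1,H2}. The obstructions of \cite{O1,MWXYZ}, which take values in rational homology and in the $KO$-homology of the classifying space for proper actions, do not detect this class. Our main result answers the question for large primes.

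\begin{theorem}\label{main}
For every $n\ge4$ there is $p_0(n)$ such that every closed oriented psc manifold of dimension $n$ is $p$-atoral for all primes $p\ge p_0(n)$.
\end{theorem}

No assumption is made on spin structures or on the fundamental group. Our $p_0(n)$ is not explicit, and we do not treat smaller primes. Some restriction is necessary, since toral classes can have psc representatives for $p=2$ \cite{Joachim}.

Hanke's theorems state that the conditions in the next corollary are sufficient for all odd primes (\cite{H2} for (a), \cite[Theorem 7.2]{H1} for (b)). Theorem \ref{main} makes atorality necessary.

\begin{corollary}
Let $M$ be closed, connected and oriented of dimension $n\ge5$. Suppose that $\pi_1(M)$ is finite abelian and that its order has no prime factor below $p_0(n)$.
\begin{enumerate}
\item[(a)] If $M$ is not spin, it admits psc if and only if it is $p$-atoral for every $p$ dividing this order.
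\item[(b)] If $M$ is spin and $\pi_1(M)$ is an elementary abelian $p$-group, it admits psc if and only if it is $p$-atoral and $\alpha(M)=0\in KO_n$.
\end{enumerate}
\end{corollary}

Put $\cL_g=-4\Delta+\scal_g$. We write $\cL_g\ge V$ for the inequality of quadratic forms on $C_c^\infty$. Apart from classical results, the proof of Theorem \ref{main} relies on one recent preprint, which enters only in the last step.

\begin{theorem}[\cite{O3}]\label{width}
A complete connected $n$-manifold with $n\ge4$ and $\cL_g\ge1$ has a continuous map to a simplicial complex of dimension at most $n-2$ whose fibres have diameter bounded in terms of $n$ alone.
\end{theorem}

The plan is as follows. A metric which cannot be enlarged without losing scalar curvature has non-negative Ricci curvature in a weak sense (Section \ref{extremal}). In dimension $k$ this prevents short loops from generating $(\Z/p)^k$ (Section \ref{diffusions}). Minimal hypersurfaces extend this to families (Section \ref{descent}). We obtain a map to a complex with small fixed point sets, and there the cup product dies (Section \ref{cohomology}).

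\section{Enlarging a metric}

For a function $f$ put $m=e^{-f}\mathrm{vol}_g$ and $S=S(g,f)=\scal_g+2\Delta f-|df|^2$. Let $\dv_f$ and $\Delta_f$ be the divergence and Laplacian for $m$. The quadratic form of $\cL_g$ on $e^{-f/2}\phi$ is $\int(4|d\phi|^2+S\phi^2)\,dm$. So $S\ge V$ implies $\cL_g\ge V$. Conversely, if $V$ is smooth and $\cL_g\ge V$, a positive supersolution gives an $f$ with $S\ge V$. \emph{When we change $g$, we change $f$ so that $m$ stays the same.}

Bounds for $\cL_g$ can be \emph{glued}. If $\zeta_1^2+\zeta_2^2=1$ and $\cL_g\ge V_i$ near $\supp\zeta_i$, then $\cL_g\ge\sum\zeta_i^2V_i-4\sum|d\zeta_i|^2$.

Let a hypersurface $\Sigma$ with weighted mean curvature $\sh$ move with normal speed $\varphi>0$. The Gauss equation and the variation formula for $\sh$ give
\begin{equation}\label{gauss}
S(g_\Sigma,f-\log\varphi)=S+|\II|^2+|d\log\varphi|^2+\sh^2+2\dot\sh/\varphi .
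\end{equation}
If we replace $\varphi$ on the left by $\varphi w$, with $w>0$, we get ``$\ge$'' with $-2\Delta^\Sigma_fw/w$ in place of $|d\log\varphi|^2$.

Apply this to the vertical translates of the graph of a function $U$. Put $W=(1+|dU|^2)^{1/2}$, $X=\nabla U/W$ and $\sh=\dv_fX$. The graph metric $\bar g=g+dU^2$ satisfies $\bar g^{-1}=g^{-1}-X\otimes X$ and
\begin{equation}\label{graph}
\bar S=S+|\II|^2+|d\log W|_{\bar g}^2+\sh^2+2X\sh .
\end{equation}
On a closed manifold, the equation $\dv_fX=\sh(x,U)$ has a unique smooth solution if $\sh$ increases from $-\infty$ to $\infty$ in $U$ with positive derivative. Indeed, the maximum principle bounds $U$ and $|dU|$, so the continuity method applies.

\begin{lemma}\label{squeeze}
Let $v$ be a smooth function on a closed manifold, and let $\eta,\epsilon,K,c>0$. In each case below there are a function $u$ and a metric $\bar g$ of the form $\bar g^{-1}=g^{-1}-X\otimes X$ with the stated properties.
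\begin{enumerate}
\item[(a)] $|du|_{\bar g}\le\epsilon$ and $\bar S\ge S+\eta^2(u-v)^2-2\eta Xv$.
\item[(b)] If $|dv|\le K$, then $|du|_{\bar g}\le\epsilon$, $|u-v|<c$ and $\bar S\ge S-\pi^2c^{-2}K|dv|$.
\item[(c)] $|du|_{\bar g}\le2K$, $|u|\le\sup|v|$ and $\bar S\ge S+\eta^2(u-v)^2+2\eta(K|X|-Xv)-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use \eqref{graph} with $U=u/\epsilon$. For (a) take $\sh=\eta(u-v)$. For (b) take $\sh=\frac{\pi K}c\tan\frac{\pi(u-v)}{2c}$.

For (c), let $b$ be smooth and convex, zero on $[0,1]$ and equal to $t-2$ for $t\ge3$. Put $W^2=1+\delta^2|du|^2+b(|du|^2/K^2)$, $\cos\theta=1/W$, $\nu=\nabla u/|du|$ and $X=\sin\theta\,\nu$. We solve $\dv_fX=\eta(u-v)$ as before.

Put $Q(Y)=(\dv_fY)^2+2Y\dv_fY$. Then $Q(\nu)=Q(\cos\theta\,\nu)+Q(X)+(\nu\theta)^2$. Apply \eqref{gauss} to the level sets of $u$ in $g$ and in $\bar g$. The speeds are $\varphi=1/|du|$ and $\varphi W$, and the left hand sides agree. Hence
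\[ \bar S-S\ge Q(X)+|d^\Sigma\log\varphi|^2-|d^\Sigma\log(\varphi W)|^2\ge Q(X), \]
because $0\le d\log W/d\log|du|\le2$. Near critical points of $u$ this follows from \eqref{graph}. Finally $Xu\ge K|X|-\delta K^2$, and we take $\delta$ small.
\end{proof}

In a sequence of such steps we have $\sum X_a\otimes X_a\le g^{-1}$. So in dimension $n$,
\begin{equation}\label{trace}
\textstyle\sum_a|X_av_a|\le\sqrt n\,\big(\sum_a|dv_a|_g^2\big)^{1/2},
\end{equation}
however many steps there are. We also need graphs with compact support.

\begin{lemma}\label{local}
Let $\kappa>0$ and $v$ be smooth, and let $K\supset\supp dv$ be compact. Suppose that the $100$-neighbourhood $O$ of $K$ in the metric $\kappa g$ is relatively compact. For $\epsilon>0$ there is a smooth path $U_s$, $0\le s\le1$, with values between $\min sv$ and $\max sv$, equal to $sv$ outside $O$, such that $\dv_fX=\kappa(U_s-sv)$ on $K$ and
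\[ \bar S\ge S+|\II|^2+\kappa|X|^2-\tfrac{11}{10}|d\log\kappa|^2-\epsilon\quad\text{outside }K. \]
\end{lemma}

\begin{proof}
Choose $\varrho\in[\varrho_0,1]$ with $|d\varrho|\le\sqrt\kappa/50$, equal to $1$ on $K$ and to $\varrho_0$ outside the $90$-neighbourhood. Solve the equation with $\kappa'=\kappa/\varrho^2$ on a closed manifold containing $\bar O$. Outside $K$ we have $\sh^2+2X\sh\ge2\kappa'|X|^2-(X\log\kappa')^2$. Since $|d\log\kappa'|\le|d\log\kappa|+\sqrt{\kappa'}/25$, this gives the inequality. As $\varrho_0\to0$, local barriers show that $U_s-sv$ is exponentially small near $\partial O$. By interior estimates so are its derivatives. We cut it off there.
\end{proof}

\section{Finite groups acting on diffusions}\label{diffusions}

Let $(\cX,\mu)$ be a standard probability space with a Dirichlet form $\cE(u)=\int|\nabla u|^2d\mu$. We assume that the carr\'e du champ $\langle\nabla u,\nabla v\rangle$ obeys the chain rule and that $1\in D(\cE)$. Let $\Delta$ be the generator, $P_t$ the semigroup and $\nu_y^t$ its kernel. A function is \emph{$L$-Lipschitz} if its truncations lie in $D(\cE)$ and have gradient at most $L$. Put
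\[ B(v,\psi)=\int-\tfrac12\langle\nabla\psi,\nabla|\nabla v|^2\rangle+\Delta v\,\langle\nabla\psi,\nabla v\rangle+\psi(\Delta v)^2 . \]
We impose three conditions.
\begin{enumerate}
\item[(D1)] $|\nabla P_tu|\le P_t|\nabla u|$. Moreover, for Lipschitz $v\in D(\Delta)$ and bounded Lipschitz $\psi\ge0$, we have $|\nabla v|\in D(\cE)$ and $\int\psi|\nabla|\nabla v||^2\le B(v,\psi)$.
\item[(D2)] Any $k+1$ gradients are linearly dependent almost everywhere.
\item[(D3)] Only constants have zero energy, and every complex eigenfunction of modulus one is constant.
\end{enumerate}

\begin{theorem}\label{rank}
Let $H=(\Z/p)^k$ act freely by automorphisms of such a structure, with $p$ large in terms of $k$. Then for each $t>0$ and almost every $y$, there is $\gamma\in H$ such that $\nu_y^t$ and $\nu^t_{\gamma y}$ are mutually singular.
\end{theorem}

The usual semigroup interpolations \cite{BGL} turn (D1) into
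\begin{gather}
2t|\nabla P_tF|^2\le P_tF^2-(P_tF)^2\le2tP_t|\nabla F|^2,\label{poinc}\\
\sqrt{-\log P_tF}\ \text{ is $(4t)^{-1/2}$-Lipschitz if }0\le F\le1,\label{ham}
\end{gather}
and $P_te^u\le e^{P_tu+tL^2}$ for $L$-Lipschitz $u$. In pointwise arguments we use rational times and a countable family of functions, closed under our operations with rational parameters. We discard a null set so that these inequalities hold at all remaining points, and so that the kernels do not charge the discarded set.

For a finite partition $\{E\}$ put $\Psi_t=(\sqrt{P_t1_E})_E$. By \eqref{poinc}, the Gram matrix of its gradients has norm at most $1/8t$. By (D2) it has rank at most $k$. Hence $|\nabla\Psi_t|^2\le k/8t$. Applying \eqref{poinc} to $\Psi_t$ and refining the partition gives
\begin{equation}\label{conc}
\int\|\nu_z^t-\nu_y^{s+t}\|^2\,d\nu_y^s(z)\le2ks/t,
\end{equation}
where $\|\cdot\|\le2$ is the total variation. Define
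\[ \sd(y,z)=\sup_t\sqrt t\,\|\nu_y^t-\nu_z^t\|,\qquad|\gamma|_y=\sd(y,\gamma y),\qquad\diam_yH'=\max_{\gamma\in H'}|\gamma|_y . \]
Then $|\gamma|_y$ is subadditive in $\gamma$, $2$-Lipschitz in $y$, and positive for $\gamma\ne1$. We use two further facts.
\begin{enumerate}
\item[(F1)] If $\nu_y^t,\nu_z^t$ are not singular, then $\sd(y,z)<\infty$. If $\|\nu_y^t-\nu_z^t\|\le1$, then $\sd(y,z)\le C_1\sqrt t$.
\item[(F2)] If $T\ge2\sd(y,z)^2$ and $\nu_y^T(E)\ge\eta$, then $\nu_z^T(E)\ge c(\eta)>0$.
\end{enumerate}
For (F1), let $|F|\le1$. The function $P_sF$ has variance at most $t/s$ under both measures, so its two means differ by $O(\sqrt{t/s})$. For (F2), apply the same reasoning to $\sqrt{-\log P_{T/2}1_E}$. Everything above also holds if only functions invariant under a subgroup are used.

By (D3), $\diam_yH$ is either infinite almost everywhere or finite almost everywhere. In the first case (F1) proves the theorem. \emph{We assume the second case and derive a contradiction.} No constant depends on $p$ or $\cX$.

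\subsection*{Tame points}

Let $D_j(y)$ be the least diameter of a subgroup of rank $j$. The diameter $s$ of any subgroup $H'\ne1$ is within a factor $2$ of some $D_j$. Indeed, take the first $j$ with $D_j\ge s$. If $j>1$, add $H'$ to a subgroup realizing $D_{j-1}$.

Let $s_j(y)$ be $D_j(y)$ rounded to a power of $2$. For powers of two $a>0$ and $K>1$, let $\mathcal K_{j,a,K}(y)$ be the relative entropy of $\nu_y^{t}$ with respect to $\nu_y^{Kt}$, where $t=as_j(y)^2$. We claim that
\begin{equation}\label{entropy}
\int\mathcal K_{j,a,K}\,d\mu\le CK(1+a).
\end{equation}
Differentiating in $s$ gives the Donsker--Varadhan inequality
\[ \int\phi^2\log(F/P_sF)\le s\,\cE(\phi). \]
Use it with $F=P_t1_E$, $t=a4^i$, $s=(K-1)t$ and $\phi=\vartheta(D_j/2^i)\sqrt F$, where $\vartheta$ is a bump function equal to $1$ on $[\frac12,2]$. Summing over $E$ and $i$ gives \eqref{entropy}.

Given $\eta>0$ and an integer $J$, it follows that outside a set of measure $\eta$,
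\[ \mathcal K_{j,a,K}\le C(\eta,a,K)\quad\text{and}\quad\frac1J\sum_{i=1}^J\mathcal K_{j,4^{-i}a,K}\le C(\eta,a,K)\quad\text{for all }j,a,K. \]
We call such points \emph{tame}. Recall that bounded relative entropy implies uniform absolute continuity. A \emph{$\chi$-function} is one which transforms by the character $\chi$.

\begin{lemma}\label{char}
Let $y$ be tame, $H'\ne1$ and $s=\diam_yH'$.
\begin{enumerate}
\item[(a)] At least a proportion $c(\epsilon)$ of the elements of $H'$ have $|\gamma|_y\le\epsilon s$.
\item[(b)] There are a character $\chi\ne1$ of $H'$, a time $t\ge s^2/16$ and a $\chi$-function $F$ with $|F|\le1$ and $\sqrt t\,|P_tF(y)|\ge cs$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose dyadic times $t\sim(\epsilon s/2C_1)^2$, $t'\sim t/16k$ and $T\sim2s^2$, rounding $t,t'$ down and $T$ up. By \eqref{conc}, the set $E=\{z:\|\nu_z^t-\nu_y^{t+t'}\|\le\frac12\}$ has $\nu_y^{t'}(E)\ge\frac12$. By tameness and (F2), $\nu_y^T(\gamma E)\ge c(\epsilon)$ for all $\gamma\in H'$. If $E$ meets $\gamma E$, then $|\gamma|_y\le\epsilon s$ by (F1). Summing over $\gamma$ proves (a).

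(b) Choose $t\ge s^2/16$ and $|F|\le1$ so that $\varphi(\gamma)=\sqrt tP_tF(\gamma y)$ has oscillation at least $s/2$. This function is $1$-Lipschitz on $H'$. Let $\beta$ be the uniform measure on the ball of radius $s/32$. Then $\varphi*\beta*\beta$ has oscillation at least $s/4$, and $\sum_\chi|\hat\beta(\chi)|^2\le C$ by (a). So $|\hat\varphi(\chi)|\ge cs$ for some $\chi\ne1$. Replace $F$ by its $\chi$-component.
\end{proof}

\subsection*{Counting directions}

Let $E_d(C)$ be the set of $y$ with the following property. There are a subgroup $H'$ of rank $k+1-d$, a scale $s>0$ with $\diam_yH'\le Cs$, and $H'$-invariant functions $F_1,\dots,F_d$ bounded by $1$, such that the Gram matrix of the $s\nabla P_{s^2}F_a$ at $y$ is at least $1/C$.

We show by induction on $d\le k+1$ that $\mu(E_d(C))\ge1/C$ for some $C$ and all large $p$. For $d=k+1$ this contradicts (D2). Lemma \ref{start} starts the induction. The inductive step follows from the next lemma and Stein's maximal inequality $\|\sup_TP_T1_E\|_2^2\le C\mu(E)$.

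\begin{lemma}\label{step}
Given $d\le k$, $C$ and $\eta$, there are $J$ and $C'$ such that, for large $p$, every tame $y\in E_d(C)$ satisfies $\sup_T\nu_y^T(E_{d+1}(C'))\ge1/C'$.
\end{lemma}

\begin{proof}
Suppose not. Take a sequence of counterexamples in which $J\to\infty$, while $C'$ and $p$ tend to infinity as fast as we like relative to $J$. Put $s_0=\diam_yH'$, and let $H''$ be the kernel of the character in Lemma \ref{char}. Fix a dyadic $t$ with $C_1\sqrt{2t}<1$.

Put $x^\tau=(sP_{s^2-\tau}F_a)_a$, and let $\Gamma^\tau$ be the Gram matrix of its gradients. Then $\Gamma^\tau\le P_{\tau'-\tau}\Gamma^{\tau'}$ for $\tau\le\tau'$. So $\nu_y^\tau(\Gamma^\tau)$ increases with $\tau$, is at least $1/C$, and is bounded for $\tau\le s^2/2$. By the pigeonhole principle we can choose a dyadic unit of length, comparable to $2^{-i}s_0$ with $J/2\le i\le J$, in which:
\begin{itemize}
\item $\nu_y^{\tau}(\Gamma^{\tau})$ increases by $o(1)$ between $\tau=1$ and some $\tau_1\to\infty$;
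\item $\nu_y^t$ has bounded entropy relative to $\nu_y^8$.
\end{itemize}

Let $\sd''$ be defined like $\sd$, using $H''$-invariant functions. By Lemma \ref{char}(a) and since $p$ is large, some element of $H'\setminus H''$ has length at most $1$. By (b), one of its powers has $\sd''$-length at least $cs_0$. So some $\gamma\in H'$ has $1\le\sd''(y,\gamma y)\le2$. By (F1) there is an $H''$-invariant $F$ with $|F|\le1$ and
\begin{equation}\label{separated}
|P_{2t}F(\gamma y)-P_{2t}F(y)|\ge1 .
\end{equation}

From now on all functions are $H''$-invariant, and $\approx$ means that the difference tends to zero in $\nu_y^8$-probability. By (F2), this relation is preserved by $\gamma$. Put $x=x^8$ and $x'=x^{8+t}$, so that $x=P_tx'$. We have $\Gamma^8\approx P_{\tau_1-8}\Gamma^{\tau_1}$, and the variance of the right side tends to zero. After an affine change we may therefore assume that $\Gamma^8\approx1$ and $\nu_y^8(x)=0$. The laws of $x$ and $x'$ are tight by \eqref{poinc}.

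Let $F'$ be bounded. By \eqref{conc} and (F1), $\diam H''\le Cs_0$ with probability tending to one. Since $E_{d+1}(C')$ has probability tending to zero,
\[ \nabla P_tF'\approx\sum_a\langle\nabla P_tF',\nabla x_a\rangle\nabla x_a . \]
(To compare with the definition of $E_{d+1}$, truncate $x'$ at a large constant. By \eqref{poinc} this changes $\nabla P_tx'$ little in probability.)

The quadratic form $P_tu^2-(P_tu)^2-2t|\nabla P_tu|^2$ is non-negative. At $u=x_a'$ it is at most $2t(P_t|\nabla x'_a|^2-|\nabla x_a|^2)\approx0$. By Cauchy--Schwarz,
\[ 2t\langle\nabla P_tF',\nabla x_a\rangle\approx P_t(x_a'F')-x_aP_tF' . \]
For $\varphi\in C_c^\infty(\R^d)$ put
\[ U=P_t\big(\varphi(x')\,e^{|x'-\zeta|^2/4t}F\big)\Big|_{\zeta=x}. \]
The last two relations hold locally uniformly in $\zeta$, by equicontinuity. With the chain rule they give $\nabla U\approx0$. Apply \eqref{poinc} to $\arctan U$ times a cutoff in $|x|/R$, and let $R\to\infty$. This shows that $U\approx\mathrm{const}$, so $U\circ\gamma\approx U$.

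Now replace $\varphi$ by $\varphi e^{-|\cdot-\zeta_0|^2/4t}$, with $\zeta_0$ in a fine net. Since $x\circ\gamma=x$, we get $P_t(\varphi(x')F)\circ\gamma\approx P_t(\varphi(x')F)$. Letting $\varphi\uparrow1$ gives $P_tF\circ\gamma\approx P_tF$. By the entropy bound, this also holds in $\nu_y^t$-probability. That contradicts \eqref{separated}.
\end{proof}

\begin{lemma}\label{start}
There is $C$ such that $\mu(E_1(C))\ge1/C$.
\end{lemma}

\begin{proof}
Suppose not. By the maximal inequality we get a sequence of examples, with $C\to\infty$, and sets $Y$ of positive measure with the following properties. The points of $Y$ are tame, and $\sup_T\nu_y^T(E_1(C))=o(1)$ on $Y$. After rescaling, $s_k=1$ on $Y$. Put $t=1/256$.

\emph{Step 1: the spectral gap on $H$-invariant functions tends to infinity.} In this step all sets and functions are $H$-invariant, and measures are compared on such sets.

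Let $y\in Y$. With $\nu_y^{2t}$-probability $1-o(1)$, we have $|\nabla P_tF|\le o(1)\sup|F|$ for all $F$. By \eqref{ham}, the logarithmic derivative of the kernel has uniformly Gaussian tails. So this improves to
\begin{equation}\label{small}
|\nabla P_tF|^2\le o(1)\,P_tF^2 .
\end{equation}
The proof of \eqref{conc} now gives a set $A_y$ with $\nu_y^{2t}(A_y)=1-o(1)$, on which \eqref{small} holds and all $\nu_z^t$ are $o(1)$-close to each other. By tameness $\nu_y^t(A_y)=1-o(1)$. So for $z\in A_y$, the measures $\nu_z^t$, $\nu_y^{2t}$ and $\nu_z^{2t}$ are $o(1)$-close.

The union $A$ of the $A_y$ is analytic and has positive measure. It satisfies $P_t1_A=1-o(1)$ on $A$. Let $\rho$ be the essential supremum of the $1$-Lipschitz functions which vanish on $A$. It is finite by (D3).

By \eqref{ham}, $P_t1_A=1-o(1)$ on $\{\rho\le R\}$ for some $R\to\infty$. So $P_t\rho\le1$ there, by \eqref{poinc}. If $v$ is $1$-Lipschitz and non-positive on $\{\rho\le R\}$, then $\min(\rho,R)+v_+$ is $1$-Lipschitz, hence at most $\rho$. Taking $v=P_t\rho-1$ gives $P_t\rho\le1+(\rho-R)_+$. Therefore
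\[ P_te^{2\rho}\le Ce^{2(\rho-R)_+},\qquad\text{and so}\qquad\int e^{2\rho}<\infty . \]

Put $\|v\|_*=\sup e^{-\rho}|\nabla v|$, and suppose $\|v\|_*\le1$. Then $|\nabla P_tv|\le Ce^{(\rho-R)_+}$ everywhere. On $A$ we have $|\nabla P_tv|=o(1)$, by \eqref{small} and \eqref{poinc}. Applying (D1) once more gives $\|P_{2t}v\|_*=o(1)$. Iteration and the spectral theorem show that the gap tends to infinity.

We also have $|P_tv-P_{2t}v|\le o(1)\|v\|_*$ on $A$. Summing over the iterates gives $P_tv=\int v+o(1)\|v\|_*$ on $A$. Hence $P_{2t}v=\int v+o(1)\|v\|_*$ on $Y$.

\emph{Step 2: an eigenfunction of constant modulus.} Lemma \ref{char}(b) gives a $2$-Lipschitz $\chi$-function $v$ with $|P_{2t}v(y)|\ge c$ for some $y\in Y$. By Step 1, $|v|$ is $o(1)$-close in $L^2$ to a constant which is at least $c/2$. Normalizing $v$, we get a $\chi$-function $u_0$ with $|u_0|\le1$, $|\nabla u_0|\le C$ and $\int(1-|u_0|^2)^2=o(1)$.

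Fix $K\ge10C^2$, and minimize $\int|\nabla u|^2+K(1-|u|^2)^2$ over $\chi$-functions. A minimizer exists for the following reason. Let $w$ be a $\chi$-function orthogonal to $u_0$. Applying the gap to $w\bar u_0$ and to $|w|$ gives $\cE(w)\ge2K\|w\|_2^2$. So the quadratic part of the functional is non-negative on a closed hyperplane, and the functional is weakly lower semicontinuous.

Put $a=|u|^2$ and $\bar a=\int a$. Then $a\le1$, $\bar a\ge\frac12$ and $\Delta u=-2K(1-a)u$. By \eqref{poinc}, $|\nabla u|\le C$. Local branches $\theta$ of $\arg u$ satisfy $\Delta\theta=-\langle\nabla a,\nabla\theta\rangle/a$.

Let $\varphi$ be a smooth function of $a$, equal to $0$ for $a\le\frac18$ and to $1$ for $a\ge\frac14$. Put $b=\varphi|\nabla\theta|$. Apply (D1) to the branches $\theta$, with weight $\varphi^2$ times a partition of unity on the circle, and add up. This gives $\|\nabla b\|_2\le C\|\nabla a\|_2$. Moreover,
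\[ \tfrac12\Delta a=ab^2-2K(1-a)a+O(|\nabla a|+|a-\bar a|). \]
Multiply by $a-\bar a$ and integrate. We find
\[ \|\nabla a\|_2^2\le C\|a-\bar a\|_2\Big(\|a-\bar a\|_2+\big\|b-\textstyle\int b\big\|_2+\|\nabla a\|_2\Big)\le o(1)\|\nabla a\|_2^2 . \]
So $a$ is constant, and $u$ is an eigenfunction of constant modulus. Since $\chi\ne1$, this contradicts (D3).
\end{proof}

This completes the proof of Theorem \ref{rank}.

\section{Metrics which cannot be enlarged}\label{extremal}

Let $G$ be a finite abelian group, $H\subset G$ a subgroup, and $\tilde N\to N$ a $G$-covering.

\begin{definition}
A \emph{$V$-stretching} of a metric $g$ on $N$ is the endpoint of a smooth path of metrics $g_s\ge g$ which starts at $g$, is constant outside a compact set, and satisfies $\cL_{g_s}\ge V$.

An \emph{$H$-field} is a finite family $\psi=(\psi_l)$ in $C_c^\infty(\tilde N)$ which is permuted by $G$, and whose members sum to zero over each $H$-orbit. Its \emph{size} is $\sum_l\sup\psi_l^2$.
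\end{definition}

Thus an $H$-field is an equivariant map to a representation $\mathbb V$ with $\mathbb V^H=0$. For $\Lambda\ge\theta>0$ put $T_0=2+\log(\Lambda/\theta)$ and $C_0=16|G|^2$.

\begin{proposition}\label{base}
Let $(N,g)$ be complete of dimension $k\ge1$, and let $H\cong(\Z/p)^k$ with $p$ as in Theorem \ref{rank}. Suppose $\cL_g\ge V+\theta+\Theta$, where $V,\Theta$ are smooth and $\Theta>0$ is proper. For every $A>0$ there are a $V$-stretching $g'$ and an $H$-field $\psi$ of size at most $C_0T_0$ with
\[ \cL_{g'}\ge V+A|d\psi|_{g'}^2+\Lambda(1-|\psi|^2)_+ . \]
\end{proposition}

\begin{proof}
Choose a locally finite family $\Phi=(\phi_j)$ in $C_c^\infty(N)$ which separates points and has $|d\Phi|^2\le\Theta/3$. Call $\tau\in[0,T_0]$ \emph{reached} if there are a $V$-stretching $g'$ and an $H$-field $\psi$ of size at most $C_0\tau$ with
\[ \cL_{g'}\ge V_\tau:=V+\tfrac13(2-\tau/T_0)\Theta+|d\Phi|_{g'}^2+A|d\psi|_{g'}^2+\omega,\qquad\omega=\theta e^{\tau-|\psi|^2}. \]
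The value $0$ is reached, and it suffices to reach $T_0-1$. If this is impossible, there is a sequence $\delta\to0$ with values $\tau$ which are reached while $\tau+\delta^2$ is not. For each term choose $g'$, $\psi$ and $f$ with $S\ge V_\tau$.

\emph{Step 1: graphs.} Enumerate the pairs $(\lambda_a,v_a)$, where $\lambda_a$ is a positive integer and $v_a$ is a rational polynomial in the $\phi_j$ and in symbols $u_1,\dots,u_{a-1}$. Arrange that every such pair occurs.

For $a=1,\dots,\lfloor1/\delta\rfloor$ in turn, apply Lemma \ref{local} to $\delta_av_a$, with $\kappa=\lambda_a$ and $\delta_a=c_a\delta$. Call the result $\delta_au_a$. Then $|u_a|\le C_a$, and $\dv_fX_a=\delta_a\lambda_a(u_a-v_a)$ on a compact set as large as we wish.

Step $a$ increases $S$ by at least $|\II_a|^2+|X_a|^2-\lambda_a\delta_a^2|dv_a|^2$, up to an arbitrarily small error. At that moment $|du_b|\le|X_b|/\delta_b$ for $b<a$. So if the constants $c_a$ decrease fast enough, the final metric satisfies
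\[ S\ge V_\tau+\delta^2\big(\tfrac12\cG-\Theta/12T_0\big),\qquad\cG=\delta^{-2}\sum_a(|\II_a|^2+|X_a|^2). \]
From now on $g$, $f$ and $\nabla$ refer to this metric. Write $\Delta=\Delta_f$ and $\Ric_f=\Ric+\nabla^2f$.

\emph{Step 2: choice of a measure.} Consider compactly supported tensors $0\le\sigma\le g^{-1}$ such that
\begin{equation}\label{form}
\int(|\nabla\sigma|^2+|\dv_f\sigma|^2)q^2\,dm\le\int(q^2+|dq|^2)\,dm\quad\text{for all }q .
\end{equation}
Replace $g^{-1}$ by $g^{-1}-\sigma'$, where $\sigma'=\delta^{3/2}\sigma$. If $\mathsf C$ is the change of the Christoffel symbols, then $\Ric_f$ changes by $\dv_f\mathsf C-\mathsf C^k_{il}\mathsf C^l_{kj}$. Since $S=\operatorname{tr}\Ric_f+\Delta f$, the change of $S$ is
\[ -\langle\Ric_f,\sigma'\rangle+\dv_fZ+O(|\nabla\sigma'|^2),\qquad|Z|\le C|\nabla\sigma'|+|\dv_f\sigma'| . \]
Also replace $\psi$ by $\psi\oplus\delta w$, where $w$ is an $H$-field of size at most $C_0$. By \eqref{form}, the form of $\cL-V_{\tau+\delta^2}$ for the new data is at least $\delta^2\mathcal P$, where
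\begin{multline*}
\mathcal P=\int\delta^{-2}|d\phi|^2+\phi^2\Big(\tfrac12\cG+\frac\Theta{6T_0}+\omega(|w|^2-1)-A|dw|^2\\
-\delta^{-1/2}\langle\Ric_f-d\Phi\otimes d\Phi,\sigma\rangle\Big)dm .
\end{multline*}
If $\mathcal P\ge0$ for all $\phi$, then $\tau+\delta^2$ is reached. Indeed, along the paths of Step 1 and along the segment from $0$ to $\sigma$ we lose only $O(\delta^2)$, so $\cL\ge V$ persists. Hence for each $(\sigma,w)$ there is $\phi$ with $\int\phi^2dm=1$ and $\mathcal P<0$.

Now $\mathcal P$ is convex in $\phi^2$ and has compact sublevel sets in $L^1$, since $\Theta$ is proper. It is affine in $(\sigma,w)$, if convex combinations of fields are formed by weighted direct sums. By the minimax theorem, \emph{a single $\phi$ has $\mathcal P\le0$ for all $(\sigma,w)$}. In particular,
\begin{gather}
\int|d\phi|^2dm\le C\delta^2,\qquad\int\phi^2(\cG+\Theta)\,dm\le C,\nonumber\\
\int\phi^2\langle\Ric_f-d\Phi\otimes d\Phi,\sigma\rangle\,dm\ge-C\delta^{1/2}.\label{ricci}
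\end{gather}

\emph{Step 3: estimates.} Put $\varsigma^2=1+\delta^{-2}\sum|X_a|^2$. Then $|d\varsigma|^2\le\cG$. Let $\chi$ be a logarithmic cutoff in $\varsigma$, equal to $1$ for $\varsigma\le\delta^{-1/200}$ and to $0$ for $\varsigma\ge\delta^{-1/100}$. Multiply it by a $\delta$-Lipschitz cutoff which equals $1$ on $\{\Theta\le1/\delta\}$ and is supported where the equations of Step 1 hold. Then $\varphi=\chi\phi$ satisfies
\[ \int\varphi^2dm\to1,\qquad\int\varsigma^2|d\varphi|^2dm\to0 . \]
On $\supp\chi$, the metrics of Step 1 differ by $O(\delta^2\varsigma^2)$ and their connections by $O(\delta^2\varsigma\sqrt\cG)$. So there $|du_a|\le C_a\varsigma$ and $|\nabla^2u_a|^2\le C_a\cG$. Also
\[ \Delta u_a-\lambda_a(u_a-v_a)\to0\quad\text{in }L^2(\varphi^2m). \]
Integration by parts then bounds $\int\varphi^2|du_a|^4dm$.

Let $u$ be a linear combination of the $u_a$. Let $\beta$ be a $u_c$ for which $v_c$ is a square plus a positive constant. Put $Y=\chi\sqrt\beta\,\nabla u$ and $q=|\nabla Y|^2+(\dv_fY)^2$. Then $\int\phi^2q\,dm\le C$.

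Solve $(1-\Delta+\delta^{1/10}q)\chi'=1$ with Neumann conditions on a large compact domain. Then $0<\chi'\le1$. Testing with $\phi^2(1-\chi')$ gives
\[ \int\phi^2\big(|d\chi'|^2+(1-\chi')^2\big)dm\le C\delta^{1/10}. \]
Testing with $\chi'$ times a square shows that $|d\chi'|^2+\delta^{1/10}q\chi'^2\le C(1-\Delta)$ as quadratic forms. Hence $\sigma=\delta^{1/10}\chi'^2\,Y\otimes Y$ satisfies \eqref{form}.

Insert this $\sigma$ in \eqref{ricci}, and integrate Bochner's formula against $(\chi'\varphi)^2\beta m$. The terms containing $d(\chi'\varphi)$ tend to zero. With respect to the measure $(\chi'\varphi)^2m$ we obtain
\begin{equation}\label{preB}
\int\beta\big(|\nabla^2u|^2+|d\Phi(\nabla u)|^2\big)\le\int\tfrac12\Delta\beta\,|du|^2+\Delta u\,\langle d\beta,du\rangle+\beta(\Delta u)^2+o(1).
\end{equation}

\emph{Step 4: the limit.} Under $\varphi^2m$, consider the joint law of the point of $N$, the $u_a$, and the $\Gamma_{ab}=\langle du_a,du_b\rangle$. These laws are tight. Pass to a limit $(\cX_0,\mu_0)$.

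Let $\mathcal A$ be the algebra generated by the $u_a$. On $\mathcal A$, the chain rule together with $\Delta u_a=\lambda_a(u_a-v_a)$ and the $\Gamma_{ab}$ defines a carr\'e du champ and a symmetric operator $\Delta$ with values in $L^2$.

The algebra $\mathcal A$ is dense in $L^2$. First, $\|u_a-v_a\|_2^2\le C(v_a)/\lambda_a$, so its closure contains the $\phi_j$. Next, let $v_c=u_au_b$ and $z=\Delta u_c$. Then $\Delta z=\lambda_c(z-\Delta v_c)$, so $\|z\|_2^2+\cE(z)/\lambda_c\le C$. Smooth compactly supported functions of finitely many coordinates (including $\Gamma_{aa},\Gamma_{bb}$ along with $\Gamma_{ab}$) have bounded energy along the sequence. Testing against them shows that $z\rightharpoonup\Delta v_c$ as $\lambda_c\to\infty$. So the closure also contains the $\Gamma_{ab}$.

The closure of the energy on $\mathcal A$ is thus a Dirichlet form satisfying (D2). Writing $J_\lambda=\lambda(\lambda-\Delta)^{-1}$, we have $u_a=J_{\lambda_a}v_a$. So the $u_a$ span a core for $\Delta$.

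Testing against $\mathcal A$ and integrating by parts shows that weighted energies are lower semicontinuous under our limit. In particular, Lipschitz functions on $N$ stay Lipschitz. It also shows that $\langle d\phi_j,du\rangle$ converges weakly. So \eqref{preB} gives $|\nabla u|\in D(\cE)$ and
\begin{equation}\label{B}
\int\beta\Big(|\nabla|\nabla u||^2+\sum_j\langle\nabla\phi_j,\nabla u\rangle^2\Big)\le B(u,\beta).
\end{equation}

We extend \eqref{B} in the usual way, compare \cite{Savare}. For $u=J_\lambda v$ and $\beta=J_\lambda\beta'$, it yields $|\nabla J_\lambda v|^2\le J_\lambda|\nabla v|^2$. Hence \eqref{poinc} holds, and the $u_a$ are Lipschitz. For such $u$, \eqref{B} extends to all bounded $\beta\ge0$ in $D(\cE)$. By closure it extends to all $u\in D(\Delta)$, provided $|\nabla\beta|^2\le C(1-\Delta)$ as forms. This condition holds if $\beta$ is Lipschitz or has bounded Laplacian.

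The inequality is also local. Suppose $u\in D(\cE)$ has weak Laplacian $w\in L^2$ on $\{\zeta>0\}$, where $\zeta$ is Lipschitz. Then $z=\Delta J_\lambda u-J_\lambda w$ has norm $O(\sqrt\lambda)$ and solves $\Delta z=\lambda z$ there. Two applications of Caccioppoli's inequality show that $z\to0$ on $\{\zeta\ge c\}$. So \eqref{B} holds for $u$ and weights supported in $\{\zeta\ge2c\}$.

\emph{Step 5: the covering.} Put $\cX=\cX_0\times_N\tilde N$, with the lifted measure and form. By locality and completeness of $N$, \eqref{B} holds on $\cX$, and so do its consequences above. The weight $\beta(|\nabla u|^2+\epsilon)^{-1/2}$ then gives $|\nabla J_\lambda v|\le J_\lambda|\nabla v|$. This proves (D1).

Indicators of $P_t$-invariant sets have zero gradient. So the countably many relations which define the form and give \eqref{B} pass to almost every ergodic component of $\cX_0$. The covering of such a component splits into finitely many ergodic components. We check (D3) on one of them.

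Let $e^{i\vartheta}$ be an eigenfunction. Then $\Delta\vartheta=0$ and $|\nabla\vartheta|$ is constant, so $B(\vartheta,\beta)=0$ for local branches. The derivation $\partial=\langle\nabla\vartheta,\nabla\cdot\rangle$ is skew-symmetric, and $\partial\phi_j=0$ by \eqref{B}. Since $B(\cdot,\beta)$ is a non-negative quadratic form, polarization gives
\[ \cE(\beta,\partial u_a)=\int\Delta u_a\,\partial\beta=-\lambda_a\int\beta\,\partial(u_a-v_a). \]
By induction on $a$, $\partial u_a=0$. So $\partial=0$, and $\vartheta$ is constant.

Hence the conclusion of Theorem \ref{rank} holds on $\cX$. (On components which $H$ does not preserve, it is trivial.)

\emph{Step 6: the contradiction.} Take $t$ large and a fine partition. Outside a set of small measure, $|\Psi_t-\Psi_t\circ\gamma|^2\ge\frac32$ for some $\gamma\in H$.

Put $v=\sin(\langle\mathbf g,\Psi_t\rangle+\mathbf a)$, with a standard Gaussian vector $\mathbf g$ and a uniform phase $\mathbf a$. Let $w$ be the family of all $G$-translates of the functions $2(v-v\circ\gamma)$, $\gamma\in H$. Its size is at most $C_0$, and its expected energy is $O(1/t)$. Outside the small set, the expectation of $|w|^2$ is at least $2$. So for a weak limit $\omega\ge0$ of our bounded functions $\omega$, some choice gives
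\[ \int\omega(|w|^2-1)-A|\nabla w|^2\ge-\epsilon,\qquad\cE(v)\le\epsilon, \]
with $\epsilon$ as small as we like.

Approximate $v$ on each sheet over a small ball by an element of $\mathcal A$, and patch with a partition of unity on $\tilde N$. The derivatives of the partition meet only differences of these approximations, which are small. After truncating and cutting off, we get fields $w$ along the original sequence with $\mathcal P\ge\min\Theta/6T_0-C\epsilon>0$ for $\sigma=0$. This contradicts the choice of $\phi$.
\end{proof}

\section{Descent to minimal hypersurfaces}\label{descent}

\begin{proposition}\label{family}
Let $H\cong(\Z/p)^r$ with $r\ge1$, and let $(N,g)$ be complete of dimension $1\le k\le j+r$. Suppose that $p$ is large in terms of $k$, and that $\cL_g\ge V+(j+1)\theta+\Theta$, with $V,\Theta$ as before. Let $F:N\to\R^j$ be smooth and bounded, with $|dF_a|\le\epsilon\le\theta/(16\sqrt\Lambda)$.

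Then for every $A$ there are a $V$-stretching $g'$, an $H$-field $\psi$ of size at most $C_0T_0$, and $\xi\in C_c^\infty(N,[-8,8]^j)$ with $|d\xi_a|_{g'}<2\epsilon$, such that
\[ \cL_{g'}\ge V+A|d\psi|^2+\Lambda(1-|\psi|^2-|F+\xi|^2)_+ . \]
\end{proposition}

\begin{proof}
If $k\le r$, apply Proposition \ref{base} to a subgroup of rank $k$. Otherwise we pass from $(k,j)$ to $(k-1,j-1)$.

Let $c$ be a smooth increasing function with $|c|\le2$, $c'\le1$ and $c(t)=t$ on $[-1,1]$. Put $K=\{\Theta\le2\Lambda\}$. Let $\zeta$ be a compactly supported cutoff equal to $1$ on $K$. Choose $v\in C_c^\infty(N)$ with $|dv|\le2\epsilon$ and $v=F_1$ on $\supp\zeta$.

\emph{The hypersurface.} Apply Lemma \ref{local} to $Lv$, with $\kappa=\sqrt\Lambda/L$ and $L\to\infty$, and call the result $Lu$. On an exhausting sequence of compact sets we have $\sh=\sqrt\Lambda(u-v)$. By \eqref{graph} we gain $\Lambda\zeta\,c(u-F_1)^2+|d\log W|^2$, and we lose at most $\theta/4+o(1)$.

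The functions $u$ are locally bounded in $BV$, so they subconverge in $L^1_{loc}$. Choose a level $y\in(0,1)$ of measure zero for the limit. The graphs of $z=L(u-y)$ are almost minimizing boundaries, and they converge to a cylinder. By regularity theory \cite{Maggi}, this cylinder is $(\Sigma\cup Z)\times\R$, where $\Sigma$ is a smooth hypersurface and $Z$ is closed of Hausdorff dimension at most $k-8$. The convergence is smooth along $\Sigma\times\R$.

\emph{A weight near $Z$.} If $Z$ is empty, put $\Omega=1$. Otherwise put
\[ \Omega=1+\sum_a\zeta_a\,r_a^{k-7}\big(\operatorname{dist}(\cdot,x_a)^2+r_a^2\big)^{-(k-4)/2}. \]
Here $x_a\in Z$, and each point of $Z$ lies in balls $B(x_a,r_a)$ of arbitrarily small radius. The $\zeta_a$ come from a fixed locally finite family of cutoffs, and $\zeta_a=1$ near $B(x_a,2r_a)$. We can make $\sum r_a^{k-7}$ as small as we wish for each cutoff.

On our graphs the mean curvature is locally bounded, and the squared distance has Laplacian at least $2(k-1)-C\operatorname{dist}$. So by direct computation and Jensen's inequality, $\Omega$ and its partial sums satisfy
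\[ -\Delta_f\Omega\ge(\Omega-1)^{1+2/(k-4)}-o(1). \]
We use $w=\Omega^{1/2}$ in the variant of \eqref{gauss}. This trades $|d\log W|^2$ for $\frac12|d\log\Omega|^2+\Theta'(\Omega)$, where $\Theta'(\Omega)\to\infty$ with $\Omega$. Passing to the limit in the quadratic forms, we get on $\Sigma$
\[ \cL\ge V+(j+\tfrac12)\theta+\Theta+\Lambda\zeta\,c(y-F_1)^2+\tfrac12|d\log\Omega|^2+\Theta'(\Omega). \]

Since $\Omega\ge c\,r_a^{-3}$ on $B(x_a,2r_a)$, the metric $\Omega^{2/3}g_\Sigma$ is complete. So $\Sigma$ has compactly supported cutoffs $\zeta'$, equal to $1$ on any given compact set, with
\begin{equation}\label{cutoff}
|d\zeta'|^2\le o(1)\,(1+|d\log\Omega|^2).
\end{equation}
They are products of a slowly varying function of $\log\Omega$ and one of the distance in this complete metric.

\emph{Completion.} Given a compact $K'\subset\Sigma$, apply Lemma \ref{local} to such a cutoff. Take for $\kappa$ a function of $\Omega$ with $|d\log\kappa|\le\frac23|d\log\Omega|$, which is a large constant near $\supp\zeta'$ and grows like $\Omega^{2/3}$. We choose the constant first and $\zeta'$ second. Then the deformation is supported in a compact set disjoint from $K'$. It puts $K'$ at distance at least $1$ from infinity. Its loss is at most $0.49|d\log\Omega|^2+o(1)$.

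Repeating this with disjoint supports gives a complete metric on $\Sigma$. We apply the inductive hypothesis to it, with $F_2,\dots,F_j$, the proper function $\Theta/2+\Theta'(\Omega)$, and the potential
\[ V_\Sigma=V+\tfrac14\theta+\tfrac12\Theta+\Lambda\zeta\,c(y-F_1)^2+\tfrac1{200}|d\log\Omega|^2 . \]
The resulting data have compact support. Gluing with a slowly varying cutoff, we may stop the completion after finitely many steps, with an arbitrarily small error. We obtain $\psi$, $\xi_2,\dots,\xi_j$ and a compactly supported path $g_s$ starting at the original metric of $\Sigma$.

\emph{Return to $N$.} Let $\beta$ be a cutoff on $\R$, equal to $1$ on $[-2,2]$. Consider the metrics $g_{s\beta(z/T)}+dz^2$ on $\Sigma\times\R$. They satisfy the slicewise bounds for $\cL$ up to $o(1)$ as $T\to\infty$. Multiply $\psi$ and $\xi_2,\dots,\xi_j$ by $\beta(2z/T)$.

Now take a long partial sum of $\Omega$, and then $L$ large. Add the compactly supported change of metric to the graph metric, using the smooth convergence, and transport the fields in the same way. Glue the bounds with a cutoff as in \eqref{cutoff}, times a slowly varying function of $z$. The terms $\theta/4$ and $|d\log\Omega|^2/200$ absorb the errors. Finally put
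\[ \xi_1=c(u-F_1)+3c(z/T), \]
cut off slowly far outside $K$.

At points of $K$ with $|z|\le T$ which are not close to $Z$, the required inequality is the one from $\Sigma$. Close to $Z$, outside $K$, and where $|u-F_1|\ge1$, we have gained at least $\Lambda$. At the remaining points $|z|\ge T$ and $|u-F_1|\le1$. There $|F_1+\xi_1|\ge2$, so no gain is required.
\end{proof}

\section{Vanishing of cup products}\label{cohomology}

Let $(M^n,g_0)$ be closed, connected, oriented and psc. Let $\tilde M$ be the covering with group $G=(\Z/p^l)^n$ defined by classes $x_1,\dots,x_n$. We assume that $p>n$, and that Theorem \ref{rank} applies for all $k\le n$. A \emph{$G$-complex} is a finite simplicial complex on which the stabilizer of each simplex fixes it pointwise. Lipschitz functions are smoothed when necessary.

\begin{definition}
A $G$-complex $B$ is \emph{attainable} if there is $\lambda>0$ with the following property. For every $\epsilon$ there are a metric $g\ge g_0$ on $M$ with $\cL_g\ge\lambda$ and an $\epsilon$-Lipschitz equivariant map $\tilde M\to B$.
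\end{definition}

A point is attainable. If $B$ is attainable and maps equivariantly to $B'$, then $B'$ is attainable.

\begin{proposition}\label{thin}
There is an attainable $B$ with $\dim B^H<n-\rk H$ for all subgroups $H\ne1$.
\end{proposition}

\begin{proof}
It suffices to consider elementary abelian $H$. Let $B$ be attainable with constant $\lambda$. Let $H$ have maximal rank $r$ among the elementary abelian subgroups violating the inequality, and put $j=\dim B^H$. We lower $\dim B^H$ without affecting the other elementary abelian subgroups of rank at least $r$. Finitely many such steps prove the proposition.

\emph{The new complex.} The barycentre of each $j$-simplex of $B^H$ has a neighbourhood $[-20,20]^j\times(\text{cone})$. Choose these charts disjointly and equivariantly. Extend the projections to $\R^j$ to an invariant Lipschitz map $F$ on $B$. For a representation $\mathbb V$ with $\mathbb V^H=0$, put
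\[ \mathcal Z=\{(b,\xi,v)\in B\times[-9,9]^j\times\mathbb V:\ (F(b)+\xi,v)\ne0\}. \]
Let $\beta$ be an invariant cutoff which equals $1$ on $[-10,10]^j\times\{\text{apex}\}$ and is supported in $[-11,11]^j\times(\text{open cone})$. The formula $(b+\beta(b)\xi,\beta(b)v)$ maps $\mathcal Z$ to the space
\[ \big(B\times0\ \cup\ \text{charts}\times\mathbb V\big)\setminus(\text{barycentres}\times0). \]
The $H$-fixed set of this space deforms onto the $(j-1)$-skeleton of $B^H$. Points of the charts are fixed by no other elementary abelian subgroup of rank at least $r$. Collapsing and applying equivariant simplicial approximation, we get a map $\mathcal Z\to B'$ to a $G$-complex with the desired dimensions.

Let $\sum\phi_O^2=1$ be an equivariant partition of unity on $\tilde M$, subordinate to small $g_0$-balls $O$. Their nerve $E$ is a free $G$-complex. So the join $B'*E$ has the same fixed sets as $B'$. We show that it is attainable, for a suitable $\mathbb V$.

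\emph{Construction of the map.} Take $\Lambda$ large, then $A$ large, then an $\epsilon$-Lipschitz map $b:\tilde M\to B$ with $\epsilon$ small. Embed $B$ in a representation. Proposition \ref{family}, applied to $F\circ b$, gives a metric $g\ge g_0$ and a map $w=(b,\xi,\psi)$ with
\[ S\ge\lambda/3+A|dw|^2+\Lambda(1-|\psi|^2-|F+\xi|^2)_+ . \]
This fixes $\mathbb V$. Below, $C$ and $c$ do not depend on $\Lambda$, $A$ or $\dim\mathbb V$. The size of $\psi$ is at most $C\log\Lambda$.

First we approximate $\psi$ by a Lipschitz field. Each function $\phi_O\psi_l$ descends to $M$. Apply Lemma \ref{squeeze}(c) to one from each orbit, with $\eta^2=\Lambda$ and $K=C\sup|\psi_l|$. The term $K|X|$ absorbs the derivative of $\phi_O$. Call the results $u_{O,l}$, and let $\psi'$ be the projection to $\mathbb V$ of $(\sum_O\phi_Ou_{O,l})_l$. This field is equivariant and $C\sqrt{\log\Lambda}$-Lipschitz. We gain $\Lambda|\psi-\psi'|^2$. By \eqref{trace} we lose at most $C\sqrt\Lambda|dw|$, plus an arbitrarily small constant.

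Next put $\hat w=(b,\xi,\psi/\sqrt{1+|\psi|^2})$, and define $\hat w'$ from $\psi'$ in the same way. The invariant map
\[ I(x)=\bigoplus_{i\le2|G|}\ \sum_{\gamma\in G}(\gamma x)^{\otimes i} \]
separates orbits. On bounded sets it is Lipschitz and has a uniformly continuous inverse on the orbit space. These bounds do not depend on the dimension, because two orbits span a subspace of dimension at most $2|G|$.

Apply Lemma \ref{squeeze}(a) to the components of $I(\hat w)$, again with $\eta^2=\Lambda$. We get a map $u$ with arbitrarily small Lipschitz constant, and we lose another $C\sqrt\Lambda|dw|$. Since $A$ is large, the function
\[ e=|u-I(\hat w')|+(1-|\psi'|^2-|F+\xi|^2)_+ \]
now satisfies $S\ge\lambda/4+c\Lambda\min(e,1)^2$. It is $C\sqrt{\log\Lambda}$-Lipschitz.

For a small $e_0>0$ independent of $\dim\mathbb V$, we can map $\{e<2e_0\}$ equivariantly to a fixed compact subset of $\mathcal Z$, with arbitrarily small local Lipschitz constant. To see this, note that by the pigeonhole principle each point $x$ lies in $B(x_0,\rho/4)$ for some ball $B(x_0,\rho)$ whose translates are equal or disjoint. Here $\rho$ is small, but bounded below independently of the dimension.

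Take a finite invariant family of such balls whose quarters cover the possible values of $\hat w'$. Give the centre $x_0$ a weight which is a bump function of the distance from $u$ to $I(B(x_0,\rho/4))$, if $\hat w'\in B(x_0,\rho)$, and weight zero otherwise. For small $e_0$, a non-zero bump forces $\hat w'$ into a translate of $B(x_0,\rho/2)$. So the weights are locally Lipschitz functions of $u$ alone. The weighted mean of the centres is close to $\hat w'$, and we retract it into $\mathcal Z$.

Finally, let $\varsigma$ be a cutoff equal to $0$ for $e\le e_0$ and to $1$ for $e\ge2e_0$. Apply Lemma \ref{squeeze}(b) to $1-\varsigma$ and to the descended functions $\varsigma\phi_O^2$, with a small fixed displacement. The loss is at most $C\log\Lambda$, and it occurs only where $e\ge e_0$. For large $\Lambda$ we therefore keep $S\ge\lambda/4$.

Subtract the displacement bound from the new functions, take positive parts and normalize. This gives an equivariant partition of unity, subordinate to $\{e<2e_0\}$ and the balls $O$, with arbitrarily small Lipschitz constants. Together with the map above it defines the required map to $B'*E$.
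\end{proof}

\begin{lemma}\label{cup}
Let $B_0$ be a $G$-complex without free orbits, such that $\dim B_0^H<n-\rk H$ for all $H\ne1$. Then every product of $n$ classes of $H^1_G(B_0;\Z/p^l)$ vanishes.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the derived direct image of $\Z/p^l$ under the projection from the Borel construction to $B_0/G$. Its stalks compute the cohomology of the stabilizers. Classes of degree one lift to the truncation $\mathcal T=\tau_{\le1}\mathcal K$.

The product $\mathcal T^{\otimes n}\to\mathcal K$, defined on the derived tensor power, is invariant under the symmetric group. Since $p>n$, it factors through the symmetrizing idempotent $\mathbf e$.

At a point whose stabilizer has rank $r$, the stalk of $\mathcal T$ has a free resolution of rank $r$ in degree one, with nothing in higher degrees. Its graded symmetric powers vanish in degrees above $r$. So the sheaf $\mathbf e\mathcal H^t(\mathcal T^{\otimes n})$ is supported where the stabilizer has rank at least $\max(t,1)$. This is a subcomplex of dimension less than $n-t$. By the hypercohomology spectral sequence, $\mathbf e\,\mathbb H^n(\mathcal T^{\otimes n})=0$.
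\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $B$ from Proposition \ref{thin}, and let $B_0$ be its non-free part. By Lemma \ref{cup}, the product of the standard generators of $H^1(G;\Z/p^l)$ lifts to
\[ H^n_G(B,B_0;\Z/p^l)=H^n(B/G,B_0/G;\Z/p^l). \]
So $x_1\cup\dots\cup x_n$ is pulled back from $B/G$, under the quotient of any equivariant map $\tilde M\to B$.

We may choose this map $\epsilon$-Lipschitz for a metric with $\cL_g\ge\lambda$, where $\epsilon$ is as small as we like. By Theorem \ref{width}, $M$ has an open cover of multiplicity at most $n-1$ and mesh at most $C/\sqrt\lambda$. For small $\epsilon$, the map $M\to B/G$ factors up to homotopy through the nerve of this cover. The nerve has dimension at most $n-2$, so the product is zero.
\end{proof}

\section{The counterexample}

\begin{example}
Let $n\ge5$, let $p\ge p_0(n)$ be odd, and put $\pi=(\Z/p)^n$. Give the circle its bounding spin structure, and map it to $B\Z/p$ by a generator. Its bordism class has order $p$. The $n$-fold product is a class $[T^n\to B\pi]\in\Omega_n^{spin}(B\pi)$ which is killed by $p$. Surgery on circles gives a representative $M\to B\pi$ which is an isomorphism on fundamental groups.
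\end{example}

The real group algebra of $\pi$ is a product of copies of $\R$ and $\mathbb C$, so its $KO$-theory has no odd torsion. Hence the Rosenberg index of $M$ vanishes. On the other hand, the cup product of the $n$ generators of $H^1(\pi;\Z/p)$ takes the value $\pm1$ on $T^n$, and therefore on $M$. By Theorem \ref{main}, $M$ has no psc metric.

\begin{corollary}
For $n\ge5$ and all sufficiently large primes $p$, the Gromov--Lawson--Rosenberg conjecture is false for $(\Z/p)^n$ in dimension $n$.
\end{corollary}

The universal covering of $M$ does admit psc. Its spin bordism class is killed by $p$, so it is zero, and \cite{Stolz} applies. It remains to find the least admissible value of $p_0(n)$.

\section{Acknowledgements}

Several of the tools used here are due to others. Formula \eqref{graph} goes back to the work of Schoen and Yau on Jang's equation. Its weighted form, and the idea of making maps contracting one coordinate at a time, come from \cite{O1,O2}; see also \cite{MWXYZ}. Gromov \cite{Gromov} observed that smooth extremal metrics have non-negative Ricci curvature.

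Theorem \ref{rank} is modelled on the bound of Kapovitch and Wilking \cite{KW} for first Betti numbers modulo large primes. Its proof borrows the heat kernel point of view of Bamler \cite{Bamler}. The estimate \eqref{ham} is Hamilton's, and Step 1 of Lemma \ref{start} is a variant of Harris's ergodic theorem. Weights near the singular set of a minimal hypersurface appear in \cite{BZ,O2} and in earlier work cited there.

\end{document}
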